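# The asymptotic k-colourability threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the k-colourability threshold of the sparse Erdős–Rényi graph, and of the random regular graph, lies at average degree $(2k-1)\ln k-1+O(\ln k/k)$. This confirms the large-k survey propagation prediction and closes the additive gap of $2\ln2-1$ between the previous bounds. The proof is a second moment argument that works beyond the condensation threshold. It weights each vertex according to the set of colours its neighbours leave available.

## 1. Introduction

Erdős and Rényi asked in 1960 for the chromatic number of $G(n,d/n)$ with $d$ fixed. Equivalently, up to which $d$ is this graph k-colourable with high probability (whp)? Put
$$d_k^*=(2k-1)\ln k-1 .$$
Krzakala, Pagnani and Weigt [13] predicted from survey propagation that the answer is $d_k^*+o_k(1)$.

**Previous results.** Achlioptas and Naor [2] proved colourability for $d<2(k-1)\ln(k-1)$. The best bounds for large $k$ date from 2013:

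- $G(n,d/n)$ is whp k-colourable if $d\le(2k-1)\ln k-2\ln2-o_k(1)$ (Coja-Oghlan and Vilenchik [10]).
- It is whp not k-colourable if $d\ge d_k^*+o_k(1)$ (Coja-Oghlan [7]).

Coja-Oghlan, Efthymiou and Hetterich [8] proved the same bounds for random regular graphs. Ayre, Coja-Oghlan and Greenhill [4] gave a variational upper bound on the threshold in both models.

The lower bound sits at the condensation transition [5], beyond which the number of colourings is typically exponentially smaller than its mean. To my knowledge, no colourability result has passed this point. Recent work establishes limiting thresholds for k-SAT [6] and NAE-SAT [18], and a variational formula for the Potts model at positive temperature [15], but does not locate the colourability threshold.

**Theorem 1.** There are absolute constants $C,k_0$ such that the following holds for $k\ge k_0$ and fixed $d$. Let $G$ be either $G(n,d/n)$ or, for integer $d$, the uniformly random d-regular graph.

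1. If $d\le d_k^*-C\ln k/k$, then $G$ is k-colourable whp.
2. If $d\ge d_k^*+C\ln k/k$, then $G$ is not k-colourable whp.

Part 1 is the new result. Part 2 is a short evaluation of the bound in [4].

Theorem 1 determines $\chi(G(n,d/n))$ whp for all $d\in[0,T]$ outside a set of measure $O(\ln^2T)$. The previous bounds left a set of measure $\Theta(T/\ln T)$. We do not prove that the threshold converges as $n\to\infty$ for fixed $k$.

**Method.** Tu, Mao and Zhao [17], generalising Maneva, Mossel and Wainwright [14], describe survey propagation over an arbitrary alphabet by *tokens*, which are subsets of the alphabet. Each constraint sends a variable the set of values it permits. The variable is then weighted, by an "obedience conditional", according to the intersection of the tokens it receives.

We build a second moment from a weight that can be described in these terms. A neighbour of colour $y$ sends the token $[k]\setminus\{y\}$, and a vertex has its weight halved if the intersection is not a singleton. Heuristically, a cluster of colourings is close to the product of these intersections, so all clusters receive about the same total weight.

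Weighted second moments go back to Achlioptas and Peres [3]. The idea of passing condensation by favouring small clusters is due to Coja-Oghlan and Panagiotou [9], for NAE-SAT. We classify overlap matrices by their concentrated rows, as in [10], and use small subgraph conditioning for regular graphs, as in [8, 12].

**Conventions.** Throughout, $k$ is large and $L=\ln k$. Until Section 6.3,
$$d=(2k-1)L-c,\qquad 1+C_0L/k\le c\le2,$$
where $C_0$ is a large absolute constant. Implied constants are absolute, except in estimates involving $n$, where $k,d$ are fixed and $n\to\infty$. We write $H$ for entropy, $\mathrm{KL}$ for relative entropy, and $\mathrm{Hel}(p,q)=\sum(\sqrt p-\sqrt q)^2$. Recall that $\mathrm{Hel}\le\mathrm{KL}$.

We use two multigraph models, with $dn/2$ an integer.

- **Model P** has $dn/2$ edges with independent uniform endpoints. Equivalently, take independent $\mathrm{Po}(d)$ degrees conditioned to sum to $dn$, and match the half-edges uniformly.
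- **Model R** is the configuration model with all degrees equal to $d$.

## 2. The weights

Consider a vertex of colour $a$ whose neighbours have colours $y_1,\dots,y_D\in[k]\setminus\{a\}$. Call it *free* if $\bigcap_i([k]\setminus\{y_i\})\ne\{a\}$. Let $q_D$ be the probability of this when the $y_i$ are independent and uniform. Call $D$ *typical* if $|D-d|\le k/100$. The weight of the vertex is
$$w=\frac{1-\frac12\mathbf 1\{\text{free}\}}{1-q_D/2}\quad\text{if $D$ is typical},\qquad w=1\quad\text{otherwise.}$$

For a proper colouring $\sigma$, let $w(\sigma)$ be the product of the vertex weights. Call $\sigma$ *balanced* if every colour class has size within $n^{0.7}$ of $n/k$. Our random variable is
$$Z=\sum_{\sigma\text{ proper, balanced}}w(\sigma).$$

For typical $D$, the Bonferroni inequalities give
$$q_D=(k-1)\Big(1-\frac1{k-1}\Big)^D+O(k^{-2})=\frac{e^{-(D-d)/k}}k\,\big(1+O(L/k)\big).\tag{1}$$
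In particular, $1/2\le w\le e^{0.6/k}$ always.

**Lemma 2.** Fix $D$, and let the $y_i$ be independent with any common law $p$. Then $\mathbb Ew\le1$, with equality for uniform $p$, and
$$\mathbb Ew^2\le1+\tfrac14q_D\mathbf 1\{D\text{ typical}\}+O(k^{-2}).$$

*Proof.* Fix two colours, and condition on which samples take one of these colours and on the values of all other samples. Both colours are most likely to appear when they are equally probable. So averaging two coordinates of $p$ does not increase $\mathbb P(\text{free})$.

A minimiser of least Euclidean norm is therefore uniform, and $\mathbb P(\text{free})\ge q_D$. For typical $D$ this gives $\mathbb Ew\le1$ and $\mathbb Ew^2\le(1-\frac34q_D)/(1-q_D/2)^2$. Now use (1). ∎

Next let a vertex have colours $a,b$ in two colourings, with weights $w,w'$. The colour pairs of its neighbours lie in the grid $([k]\setminus\{a\})\times([k]\setminus\{b\})$. A *line* is a row or column of this grid, and $\bar p$ is the uniform law on the grid.

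**Lemma 3.** Suppose $p$ gives each line mass in $[0.9/k,1.1/k]$ and each point mass at most $0.1/k$. For every $D$, if the $D$ neighbour pairs are independent with law $p$, then
$$\mathbb E[ww']\le1+k^{-1/2}\,\mathrm{Hel}(p,\bar p).$$

*Proof.* We may assume $D$ is typical. For any finite list of grid points put
$$\Phi=\big(1-\tfrac12\mathbf 1\{\text{some row is missed}\}\big)\big(1-\tfrac12\mathbf 1\{\text{some column is missed}\}\big).$$
Let $\delta=p-\bar p$ and $p_t=\bar p+t\delta$ for $0\le t\le1$. Each $p_t$ satisfies the hypotheses.

Let $G(t)$ be the mean of $\Phi$ on $D$ samples from $p_t$. Then $G(0)=(1-q_D/2)^2$ and $\mathbb E[ww']=G(1)/G(0)$. Row and column permutations act transitively on the grid and $\sum\delta=0$, so $G'(0)=0$.

Let $Y$ be a list of $D-2$ samples from $p_t$. Using $\sum\delta=0$ again,
$$G''(t)=D(D-1)\sum_{y,y'}\delta_y\delta_{y'}\,\mathbb E\big[\Phi(y,y',Y)-\Phi(y,Y)-\Phi(y',Y)+\Phi(Y)\big].$$
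The bracket has absolute value at most 2. It vanishes unless both $y$ and $y'$ lie on lines missed by $Y$. Writing $a_\ell=\sum_{y\in\ell}|\delta_y|$, we get
$$|G''(t)|\le2D^2\sum_{\ell,\ell'}a_\ell a_{\ell'}\,\mathbb P(Y\text{ misses }\ell\text{ and }\ell').$$

We have $D-2\ge1.9kL$, and the union of two distinct lines has mass at least $1.7/k$. So the probability is at most $k^{-1.71}$ if $\ell=\ell'$, and at most $k^{-3.23}$ otherwise. The double sum is thus at most $k^{-1.7}\sum_\ell a_\ell^2$.

By Cauchy–Schwarz, $a_\ell^2\le\frac5k\sum_{y\in\ell}(\sqrt{p_y}-\sqrt{\bar p_y})^2$. Hence $|G''(t)|=O(L^2k^{-0.7})\,\mathrm{Hel}(p,\bar p)$, and Taylor's theorem finishes the proof. ∎

## 3. Moment formulas

We treat three cases together. Each has a set $X$ of types and a vertex weight.

1. $X=[k]$, with weight $w$.
2. $X=[k]^2$, with weight $ww'$.
3. $X=[k]^2$, with weight $w^2$, computed from the first coordinate.

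Write $x\sim y$ if $x$ and $y$ differ in every coordinate, and let $\Gamma=\{(x,y):x\sim y\}$. An *assignment* gives each vertex a type so that adjacent vertices have related types. Its weight is the product of its vertex weights. A pair of colourings is balanced if both are.

The *label* of a half-edge is $(x,y)\in\Gamma$, where $x$ is the type at its own end and $y$ the type at the other end. Suppose $n_x$ vertices have type $x$ and $N_{xy}$ half-edges have label $(x,y)$. The *profile* is $(\pi,\mu)$, where $\pi_x=n_x/n$ and $\mu=N/(dn)$.

Profiles lie in the compact set of pairs of probability vectors with $\mu$ symmetric. In model R we also require that $\mu$ has marginal $\pi$. The *centre* $(\bar\pi,\bar\mu)$ is the pair of uniform vectors.

A *star at $x$ with intensity* $\lambda=(\lambda(y))_{y\sim x}$ has degree $\mathrm{Po}(|\lambda|)$ in model P and degree $d$ in model R, where $|\lambda|=\sum_y\lambda(y)$. Its neighbour types are independent with law $\lambda/|\lambda|$. For $\pi_x>0$, let $W_x$ be the mean vertex weight of the star with intensity $\lambda_x(y)=d\mu_{xy}/\pi_x$. Define
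$$F(\pi,\mu)=H(\pi)-\frac d2\mathrm{KL}(\mu\|\pi\otimes\pi)+\sum_x\pi_x\ln W_x .$$
We write $F_1,F_2,F_3$ in the three cases. The last sum is continuous because $\ln W_x$ is bounded, so $F$ is upper semicontinuous.

If half-edges carry labels with symmetric counts $N$, a uniform matching pairs every label with its reverse with probability
$$b(N)=\frac{\prod_{\{x,y\}}N_{xy}!}{(dn-1)!!}.$$

**Lemma 4.** The expected total weight of assignments with profile $(\pi,\mu)$ is at most $n^{O(1)}e^{nF(\pi,\mu)}$.

*Proof.* At most $e^{nH(\pi)}$ maps have type frequencies $\pi$. Fix one. The probability of label counts $N$ is a multinomial probability in model P. In model R it equals $b(N)\prod_x\big((dn_x)!/\prod_yN_{xy}!\big)$. By Stirling's formula, both are at most $n^{O(1)}\exp(-\frac{dn}2\mathrm{KL}(\mu\|\pi\otimes\pi))$.

Given $N$, the neighbour counts at the vertices are those of independent stars with intensities $\lambda_x$, conditioned to have totals $N$. The conditioning asks boundedly many Poisson or multinomial variables to equal their means, so it has probability at least $n^{-O(1)}$. The conditional mean weight is therefore at most $n^{O(1)}\prod_xW_x^{n_x}$. ∎

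We rewrite $F$. Put
$$Q=\sum_{x\sim y}\pi_x\pi_y,\qquad\mu^\pi_{xy}=\frac{\pi_x\pi_y}Q,\qquad\lambda^\pi_x(y)=\frac{d\pi_y}Q\qquad(x\sim y),$$
$$I_x=\sum_{y\sim x}\Big(\lambda_x(y)\ln\frac{\lambda_x(y)}{\lambda_x^\pi(y)}-\lambda_x(y)+\lambda^\pi_x(y)\Big)\ge0 .$$
Wherever $F$ is finite, $\sum_x\pi_xI_x=d\,\mathrm{KL}(\mu\|\mu^\pi)$ and
$$F=H(\pi)+\frac d2\ln Q+\sum_x\pi_x\Big(\ln W_x-\frac{I_x}2\Big).\tag{2}$$

Let $\mathbb E_x$ and $\mathbb E^\pi_x$ refer to the stars with intensities $\lambda_x$ and $\lambda_x^\pi$. Their relative entropy is $I_x$ in model P. In model R it is $I_x-\big(d\ln(d/|\lambda^\pi_x|)-d+|\lambda_x^\pi|\big)\le I_x$. The entropy inequality therefore gives, for bounded functions $\xi$ of the star,
$$\mathbb E_x\xi\le I_x+\ln\mathbb E_x^\pi e^{\xi}.\tag{3}$$

### The contribution of the centre

Consider case 1 or 2. Put $f=L+\frac d2\ln(1-1/k)$. The value $F^\circ$ of $F$ at the centre is $f$ or $2f$, respectively.

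Define a law $\nu$ on stars as follows. Take a uniform type, a degree $D$ that is $\mathrm{Po}(d)$ or $d$ according to the model, and independent uniform neighbour types. Then bias by the vertex weight. By Lemma 2 the bias does not change the joint law of type and degree. By symmetry, each half-edge label is uniform on $\Gamma$ given $D$.

Let $V\subset\mathbb R^\Gamma$ be the space of vectors with sum zero, and let $J$ be the operator that reverses labels. Let $A$ be $|\Gamma|/d$ times the covariance, on $V$, of the label counts of one $\nu$-star.

**Lemma 5.** Suppose $F\le F^\circ-\gamma\|(\pi,\mu)-(\bar\pi,\bar\mu)\|^2$ on a neighbourhood $U$ of the centre, for some $\gamma>0$. Then the expected total weight of balanced assignments with profile in $U$ is
$$(1+o(1))\,\det\nolimits_V\big(\mathrm{Id}-(A-\mathrm{Id})J\big)^{-1/2}\,e^{nF^\circ},$$
and the determinant is positive.

*Proof.* Let $r=|\Gamma|/|X|$. Summing over types and labels, the expected weight of all assignments with symmetric label counts $N$ is exactly
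$$e(N)=|X|^nr^{dn}\,b(N)\;\nu^{\otimes n}\Big(\text{counts}=N\,\Big|\,\sum_vD_v=dn\Big).$$
Write $N=\frac{dn}{|\Gamma|}\mathbf 1+\sqrt{\frac{dn}{|\Gamma|}}\,z$. Then $z$ lies in $V_+=\{z\in V:Jz=z\}$.

We use the lattice local limit theorem for moderate deviations [16]. For sums of i.i.d. lattice vectors with exponential moments, it says that point probabilities are asymptotic to the Gaussian density times the covolume of the lattice generated by differences of support points. This holds uniformly on the appropriate coset, within distance $O(n^{0.6})$ of the mean.

All weights are positive. So in model P the lattice is $\mathbb Z^\Gamma$, and the total degree is uncorrelated with the component in $V$. In model R the lattice consists of the vectors in $\mathbb Z^\Gamma\cap V$ with all row sums divisible by $d$. It has index $\iota=d^{|X|-1}$ in $\mathbb Z^\Gamma\cap V$. Put $\iota=1$ in model P. In both models $A$ is positive definite.

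The graph $(X,\sim)$ is connected and not bipartite. Hence every integer vector with even sum is the vector of row sums of a symmetric integer array on $\Gamma$. So the admissible symmetric $N$ form a coset of a sublattice of the same index $\iota$ in $\mathbb Z^\Gamma\cap V_+$.

For these $N$ with $\|z\|\le n^{0.1}$, the local limit theorem and Stirling's formula for $b(N)$ give
$$e(N)=(1+o(1))\,\iota\,C_n\,e^{nF^\circ}(\det A)^{-1/2}\exp\Big(-\tfrac12z^{\mathsf T}A^{-1}z+\tfrac14\|z\|^2\Big).\tag{4}$$
Here $C_n$ depends only on $n,d,|\Gamma|$, and $|\ln C_n|=O(\ln n)$.

By Hoeffding's inequality, assignments with $\|\pi-\bar\pi\|>n^{-1/3}$ contribute at most $\exp(nF^\circ-\Omega(n^{1/3}))$ to (4), a negligible fraction. The others are balanced and have profile in $U$.

By Lemma 4 and the hypothesis, profiles in $U$ with $\|z\|\ge n^{0.1}/3$ contribute at most $\exp(nF^\circ-\Omega(n^{0.2}))$. Comparing this with (4) at $\|z\|\approx n^{0.1}/2$, in each direction, shows that the quadratic form in (4) is negative definite on $V_+$. So the required total is asymptotic to the sum of (4). This is a Gaussian Riemann sum, in which $\iota$ cancels.

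To normalise it, repeat the calculation with $dn$ independent uniform labels. Then $A=\mathrm{Id}$ and $\iota=1$, and the mean of $b(N)\mathbf 1\{N=JN\}$ is exactly $|\Gamma|^{-dn/2}$. Given that the matching respects the labels, the edge counts are multinomial, so $\|z\|\le n^{0.1}$ whp. Hence $C_n\sum_Ne^{-\|z\|^2/4}\to1$, summing over all symmetric $N$ of total $dn$.

The constant we seek is therefore $\big(\det A\cdot\det(2B-\mathrm{Id})\big)^{-1/2}$, where $B$ is the compression of $A^{-1}$ to $V_+$. Finally,
$$\mathrm{Id}-(A-\mathrm{Id})J=A\big(A^{-1}(\mathrm{Id}+J)-J\big).$$
With respect to the two eigenspaces of $J$, the last factor is block triangular with diagonal blocks $2B-\mathrm{Id}$ and $\mathrm{Id}$. ∎

## 4. The unweighted exponent

In Sections 4 and 5, $X=[k]^2$ and $\rho=k\pi$ is the overlap matrix. Call $\rho$ *aligned* if some permutation $\tau$ has $\rho_{i\tau(i)}>1-L^{-1/2}$ for all $i$. Put
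$$\Delta=2f-H(\pi)-\frac d2\ln Q,\qquad g(t)=2Lt(1-t)-t\ln\frac{ek}t=t\big(\ln(kt)-1-2Lt\big).$$

**Lemma 6.**

(a) If all $\rho_{ij}\le0.9$, then $\Delta\ge0.08\,\mathrm{KL}(\pi\|\bar\pi)$.

(b) If $\rho$ is doubly stochastic, is not aligned, and has an entry above $1/50$, then $k\Delta\ge0.8$.

(c) If $\rho$ is doubly stochastic and $\varepsilon_i:=1-\rho_{ii}<0.1$ for all $i$, then
$$k\Delta\ge\frac c2+\sum_i\Big(g(\varepsilon_i)-\frac{2\varepsilon_i}k\Big)-O(L/k).$$

*Proof.* Let $\varphi(t)=t\ln(kt)-t+1/k$ and $R=\sum_{ij}(\rho_{ij}-1/k)^2=\sum_{ij}\rho_{ij}^2-1$. Then $\sum_{ij}\varphi(\rho_{ij})=k\,\mathrm{KL}(\pi\|\bar\pi)$.

Each marginal of $\pi$ has squared norm at least $1/k$. So inclusion–exclusion gives $Q\le(1-1/k)^2+R/k^2$, and
$$k\Delta\ge\sum_{ij}\varphi(\rho_{ij})-\frac{kd}2\ln\Big(1+\frac R{(k-1)^2}\Big)\ge\sum_{ij}\psi(\rho_{ij}),\tag{5}$$
where $\psi(t)=\varphi(t)-L(1+3/k)(t-1/k)^2$. We claim that
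$$\psi(t)\ge0.08\,\varphi(t)\ge0\quad\text{and}\quad\psi(t)\ge\frac{0.9}k-3t\qquad(0\le t\le0.9).\tag{6}$$
The ratio $\varphi(t)/(t-1/k)^2$ is decreasing, by Taylor's formula, because $\varphi''(t)=1/t$ is decreasing. At $t=0.9$ it is at least $(L-2)/0.9$. This gives the first bound, and also the second for $t\ge1/k$. For $t<1/k$, use $\varphi(t)+3t\ge(1-e^{-3})/k$ and $(t-1/k)^2\le k^{-2}$.

Part (a) follows from (5) and (6).

From now on $\rho$ is doubly stochastic, with rows $\rho_i$. Put $h_i=L(1-\|\rho_i\|^2)-H(\rho_i)$. Direct calculation gives
$$h_i=\sum_j\psi(\rho_{ij})+O(L/k),\qquad\sum_{ij}\varphi(\rho_{ij})=\sum_ih_i+L(R+1).\tag{7}$$
With $\zeta=R/k\in[0,1]$, Taylor expansion gives
$$\frac{kd}2\ln\Big(1+\frac R{(k-1)^2}\Big)=LR+L\,\frac{3\zeta-\zeta^2}2-\frac{c\zeta}2+O(L/k).$$
Since $3\zeta-\zeta^2\le2$, the first inequality in (5) yields
$$k\Delta\ge\sum_ih_i+\frac{cR}{2k}-O(L/k).\tag{8}$$

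Call a row *peaked* if it has an entry $1-\varepsilon_i>0.9$, and *flat* otherwise. A peaked row has $1-\|\rho_i\|^2\ge2\varepsilon_i(1-\varepsilon_i)$ and $H(\rho_i)\le\varepsilon_i\ln(ek/\varepsilon_i)$. Hence $h_i\ge g(\varepsilon_i)$. Part (c) follows from (8) and $R\ge k-1-2\sum_i\varepsilon_i$.

For (b), note that
$$g(t)-3t\ge\begin{cases}t(\ln(kt)-5)\ge-e^4/k,&0\le t\le k^{-1/2},\\ Lt/4,&k^{-1/2}\le t\le0.1.\end{cases}\tag{9}$$
Let there be $s$ peaked rows and $u=k-s$ flat rows. The peaks lie in $s$ distinct columns, which we call peaked columns. For a peaked row, let $\beta_i\le\varepsilon_i$ be its mass outside the peaked columns, and put $M=\sum_i\beta_i$. By double stochasticity, $M$ is also the total mass of the flat rows in the peaked columns.

*Case $s=0$.* By (5) and (6), $k\Delta\ge0.08\,\varphi(1/50)\ge0.8$.

*Case $s\ge1$ and $u\ge L^2$.* In (5), apply the second bound of (6) to the $su$ entries in flat rows and peaked columns. The other entries of flat rows have $\psi\ge0$. Apply (7) and (9) to the peaked rows. This gives
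$$k\Delta\ge\frac{0.9su}k+\sum_{i\text{ peaked}}\big(g(\varepsilon_i)-3\varepsilon_i-O(L/k)\big)\ge\frac sk\big(0.9u-O(L)\big)\ge\frac{0.85su}k\ge0.8 .$$

*Case $1\le u<L^2$.* For a peaked row put $\alpha_i=\varepsilon_i-\beta_i$. Then
$$H(\rho_i)\le\alpha_i\ln\frac{ek}{\alpha_i}+\beta_i\ln\frac{eu}{\beta_i},\qquad\varepsilon_i(1-\varepsilon_i)\ge\alpha_i(1-\alpha_i)+0.8\beta_i .$$
Also $\beta\ln(eu/\beta)\le1.5L\beta+uk^{-1.5}$ for all $\beta\ge0$. Therefore
$$h_i\ge g(\alpha_i)+0.1L\beta_i-uk^{-1.5}\ge0.1L\beta_i-O(1/k).$$
For flat rows use (6) and (7). Then (8) gives
$$k\Delta\ge0.1LM+0.08\sum_{i\text{ flat}}\big(L-H(\rho_i)\big)-O(1).$$
If $M\ge1/2$, this exceeds $0.8$. Otherwise any flat row has at least half its mass in $u$ columns. Its entropy is then at most $\ln2+L/2+\ln u\le2L/3$, and again $k\Delta\ge0.8$.

*Case $u=0$.* As $\rho$ is not aligned, some $\varepsilon_i\ge L^{-1/2}$. By (8) and (9), $k\Delta\ge\sqrt L/4-O(1)\ge0.8$. ∎

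## 5. The weighted exponents

By (2), in cases 2 and 3,
$$F-2f=-\Delta+\sum_x\pi_x\big(\ln W_x-I_x/2\big).\tag{10}$$

**Proposition 7.**

(a) If all entries of $\rho$ are at most $1/50$ and all row and column sums are within $1/50$ of 1, then
$$F_2\le2f-0.04\,\mathrm{KL}(\pi\|\bar\pi)-\frac d4\mathrm{KL}(\mu\|\mu^\pi).$$

(b) If $\rho$ is doubly stochastic, is not aligned, and has an entry above $1/50$, then $F_2\le2f-0.2/k$.

(c) If $\rho$ is doubly stochastic and is a limit of aligned matrices, then
$$F_3\le2f+\frac{1-c}{2k}+O(L/k^2).$$
In particular $F_3<2f$ if $C_0$ is large enough.

*Proof of (b).* By Lemma 2 and $w'\le e^{0.6/k}$, in case 2 we always have
$$\ln W_x\le0.6/k.\tag{11}$$
Combine this with (10) and Lemma 6(b).

*Proof of (a).* By (10) and Lemma 6(a), it suffices to show that
$$\ln W_x\le I_x/4+0.04\,\mathrm{KL}(\pi\|\bar\pi).\tag{12}$$
If $I_x>1$, this follows from (11). So assume $I_x\le1$.

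Let $p$ and $p^\pi$ be the normalisations of $\lambda_x$ and $\lambda_x^\pi$. Both $Q$ and $\sum_{y\sim x}\pi_y$ are $1-O(1/k)$, so $|\lambda_x^\pi|=d+O(L)$. Also $p^\pi$ gives each line mass in $[0.95/k,1.03/k]$ and each point mass at most $0.03/k$.

We use two elementary inequalities. For nonzero vectors, $\big\|v/\|v\|-v'/\|v'\|\big\|\le2\|v-v'\|/\|v'\|$. For nonnegative numbers, $(\sqrt a-\sqrt b)^2\le a\ln(a/b)-a+b$. Applying the first to vectors of square roots, and then the second, gives
$$\mathrm{Hel}(p,p^\pi)\le\frac{4I_x}{|\lambda_x^\pi|}=O\Big(\frac{I_x}{kL}\Big),\qquad\mathrm{Hel}(p^\pi,\bar p)\le5\,\mathrm{KL}(\pi\|\bar\pi).$$
Every set $S$ satisfies $\big(\sqrt{p(S)}-\sqrt{p^\pi(S)}\big)^2\le\mathrm{Hel}(p,p^\pi)=O(1/(kL))$. So $p$ meets the hypotheses of Lemma 3. Averaging that lemma over $D$,
$$\ln W_x\le2k^{-1/2}\big(\mathrm{Hel}(p,p^\pi)+\mathrm{Hel}(p^\pi,\bar p)\big),$$
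which implies (12).

*Proof of (c).* Permuting the colours in the second coordinate does not change $F_3$. So assume $\varepsilon_i=1-\rho_{ii}\le L^{-1/2}$ for all $i$. Again $|\lambda_x^\pi|=d+O(L)$.

First let $x=(a,a)$, and put $\xi=\frac12q_D\mathbf 1\{D\text{ typical}\}=O(1/k)$. Lemma 2 gives $\ln W_x\le\frac12\mathbb E_x\xi+O(k^{-2})$. In both models $\mathbb E^\pi_xe^{-(D-d)/k}=1+O(L/k)$. So (1) gives $\ln\mathbb E_x^\pi e^\xi\le\frac1{2k}+O(L/k^2)$. By (3),
$$\ln W_x-\frac{I_x}2\le\frac1{4k}+O(L/k^2).\tag{13}$$

Next let $x=(a,b)$ with $a\ne b$. Let $\mathcal B$ be the event that $D$ is not typical or some neighbour has first colour $b$. Outside $\mathcal B$, the vertex has typical degree and is free in the first colouring. Hence
$$W_x\le\tfrac14e^{1.2/k}\big(1+3\,\mathbb P_x(\mathcal B)\big).$$
A neighbour with first colour $b$ has type $(b,j)$ with $j\ne b$, and these types have total $\pi$-mass $\varepsilon_b/k$. A union bound and a Poisson tail bound give $\mathbb P_x^\pi(\mathcal B)\le3L\varepsilon_b+1/k$. Applying (3) to $\xi=6\cdot\mathbf 1_{\mathcal B}$ yields
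$$\ln W_x-\frac{I_x}2\le-\ln4+O(L\varepsilon_b+1/k).\tag{14}$$

Insert (13), (14) and Lemma 6(c) into (10), using $\sum_{a\ne b}\rho_{ab}=\varepsilon_b$ for each $b$. With $y_i=k\varepsilon_i$ and an absolute constant $C_1$,
$$k(F_3-2f)\le\frac14-\frac c2+\frac1k\sum_iy_i\Big(\ln\frac e{4y_i}+C_1\frac{Ly_i+1}k\Big)+O(L/k).$$
We bound each summand according to the size of $y_i$.

- If $y_i\le1$, it is at most $\frac14+O(L/k)$, since $\max_yy\ln\frac e{4y}=\frac14$.
- If $1\le y_i\le\sqrt k$, it is negative, since $\ln(e/4)<0$ and the error term is $O(L/\sqrt k)$.
- If $\sqrt k\le y_i\le k/\sqrt L$, it is negative, since the logarithm is at most $-L/2$ and the error term is $O(\sqrt L)$.

Thus $k(F_3-2f)\le(1-c)/2+O(L/k)$. ∎

## 6. Proof of Theorem 1

Let $\mathcal D_1$ and $\mathcal D_2$ be the determinants of Lemma 5 in cases 1 and 2.

**Proposition 8.** In both models, $\mathbb EZ^2/(\mathbb EZ)^2\to\mathcal D_1/\sqrt{\mathcal D_2}<\infty$.

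*Proof.* In case 1 we have $W_x\le1$ and $Q\le1-1/k$. So (2) gives
$$F_1\le f-\mathrm{KL}(\pi\|\bar\pi)-\frac d2\mathrm{KL}(\mu\|\mu^\pi).$$
The map $\pi\mapsto\mu^\pi$ is Lipschitz near $\bar\pi$ and sends $\bar\pi$ to $\bar\mu$. By Pinsker's inequality, this bound and Proposition 7(a) verify the hypothesis of Lemma 5 in cases 1 and 2, on small open neighbourhoods $U$.

Outside $U$, the function $F_1$ is bounded away from $f$ by compactness. There are $n^{O(1)}$ profiles, so Lemmas 4 and 5 give $\mathbb EZ\sim\mathcal D_1^{-1/2}e^{nf}$.

Split $Z^2=\sum_{\sigma,\sigma'}w(\sigma)w(\sigma')$ into three parts. Note that, as $n\to\infty$, every limit of overlap matrices of balanced pairs is doubly stochastic.

*Profiles in $U$.* By Lemma 5, these contribute $(1+o(1))\mathcal D_2^{-1/2}e^{2nf}$ in expectation.

*Non-aligned profiles outside $U$.* Every limit of such profiles is non-aligned and differs from the centre. So it has $F_2<2f$, by Proposition 7(a) and (b). By upper semicontinuity, compactness and Lemma 4, the expected contribution is $e^{2nf-\Omega(n)}$.

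*Aligned profiles.* The set of aligned pairs is invariant under exchanging $\sigma$ and $\sigma'$. Since $2w(\sigma)w(\sigma')\le w(\sigma)^2+w(\sigma')^2$, their contribution is at most the sum of $w(\sigma)^2$ over aligned balanced pairs. This is case 3. By Proposition 7(c) and the same compactness argument, its expectation is $e^{2nf-\Omega(n)}$. ∎

### 6.1 Colourability of the binomial graph

Choose a rational $d$ with $1+C_0L/k\le c\le1+2C_0L/k$. By Proposition 8 and Cauchy–Schwarz, model P is k-colourable with probability bounded away from zero.

Fix $d'<d$. Given $n$, choose $n'\ge n$ with $n'=n+O(1)$ and $dn'/2$ an integer. Model P on $n'$ vertices whp has $dn'/2-o(n)$ distinct non-loop edges, and they are uniformly distributed given their number. So it can be coupled to contain $G(n,d'/n)$ whp. Hence $G(n,d'/n)$ is k-colourable with probability bounded away from zero.

Achlioptas and Friedgut [1] proved that there is a sequence $d_k(n)$ such that, for every $\epsilon>0$, the binomial graph is whp k-colourable at average degree $d_k(n)-\epsilon$ and whp not k-colourable at $d_k(n)+\epsilon$. It follows that $\liminf_n d_k(n)\ge d$. This proves part 1 for any $C>2C_0$.

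### 6.2 Colourability of the regular graph

Degrees $d<(2k-1)L-2$ are covered by the result of [8] quoted in the introduction. So we may assume $c\le2$ and work in model R.

The numbers of cycles of lengths $\ell\ge1$ converge jointly to independent Poisson variables with means $m_\ell=(d-1)^\ell/(2\ell)$. The small subgraph conditioning theorem [11, Theorem 1] has two further hypotheses:

- (i) Under the law biased by $Z$, the cycle counts converge jointly to independent Poisson variables with means $m_\ell(1+\delta_\ell)$.
- (ii) $\mathbb EZ^2/(\mathbb EZ)^2\to\exp(\sum_\ell m_\ell\delta_\ell^2)<\infty$.

It concludes that $Z>0$ whp, conditionally on there being no cycle of any length $\ell$ with $\delta_\ell=-1$.

In case 1, let $K(\omega,\omega')$ be the $\nu$-probability that the second half-edge of a star has label $\omega'$, given that the first has label $\omega$. This matrix is symmetric and stochastic, and $A=\mathrm{Id}+(d-1)K$ on $V$. Let $\theta_i$ be the eigenvalues of $KJ$ on $V$, and put
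$$\delta_\ell=\sum_i\theta_i^\ell=\operatorname{tr}\big((KJ)^\ell\big)-1 .$$

*Hypothesis (i).* Sample a graph together with a balanced colouring, with bias $w(\sigma)$. By the proof of Lemma 5, $\|z\|\le n^{0.1}$ whp. On this event the labelled stars have density at most $e^{O(n^{0.2})}$ with respect to $\nu^{\otimes n}$. By Hoeffding's inequality, their empirical law tends to $\nu$ in probability.

So each label occurs $(1+o(1))dn/|\Gamma|$ times. Also, $nd(d-1)K(\omega,\omega')/|\Gamma|+o(n)$ ordered pairs of distinct half-edges at a common vertex have labels $\omega,\omega'$.

Given the stars, the matching is uniform among those that respect the labels. Any fixed number $j$ of disjoint compatible pairs are all matched with probability $(1+o(1))(|\Gamma|/dn)^j$. Summing over the labels around a cycle, the conditional mean number of $\ell$-cycles tends to $m_\ell\operatorname{tr}((KJ)^\ell)$.

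In joint factorial moments, vertex-disjoint cycles give the product of these means. Unions of distinct overlapping cycles have more edges than vertices and contribute $O(1/n)$. This proves (i).

*Hypothesis (ii).* Let $P$ be the projection that averages a function of the label $(a,y)$ over $y\ne a$. By colour symmetry, $K=(1-t)P+t\,\mathrm{Id}$ for some real $t$. Comparing diagonal entries,
$$1+(k-2)t=\frac{1-q_{d-1}/2}{1-q_d/2}=1+O(1/k),$$
so $t=O(k^{-2})$. On $V$ we have $PJP=-P/(k-1)$. Hence $\|(KJ)^3\|=O(k^{-2})$ on $V$, and
$$(d-1)\max_i|\theta_i|^2=O(Lk^{-1/3})<1 .$$

In case 2 the corresponding operator is $KJ\otimes KJ$, acting on $(V\otimes\mathbf 1)\oplus(\mathbf 1\otimes V)\oplus(V\otimes V)$. Therefore $\mathcal D_2=\mathcal D_1^2\prod_{i,j}(1-(d-1)\theta_i\theta_j)$. By Proposition 8,
$$\frac{\mathbb EZ^2}{(\mathbb EZ)^2}\to\prod_{i,j}\big(1-(d-1)\theta_i\theta_j\big)^{-1/2}=\exp\Big(\sum_\ell m_\ell\delta_\ell^2\Big),$$
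which is (ii).

Cycles of length $\ell\ge2$ are k-colourable and all weights are positive, so $\delta_\ell>-1$ for $\ell\ge2$. Model R is simple with probability bounded away from zero, and is then a uniform regular graph. This proves part 1 for regular graphs.

### 6.3 Non-colourability

Let $D$ be $\mathrm{Po}(d)$ for the binomial graph and $d$ for the regular graph. Put $S_j=\binom kj(1-j/k)^D$. Theorems 1.1 and 1.3 of [4], with their parameter $\alpha$ set to 0, state the following. If
$$\Sigma(d):=\mathbb E\ln\sum_{j=1}^k(-1)^{j-1}S_j-\frac d2\ln(1-1/k)<0,$$
then the graph is whp not k-colourable at every larger degree, and also at degree $d$ in the regular case.

Take $d=(2k-1)L-c$ with $|c|\le1$. The alternating sum is the probability that $D$ uniform samples from $[k]$ miss a colour, so it is at most $S_1-S_2+S_3$. Its logarithm is thus at most $\ln S_1-S_2/S_1+S_3/S_1$. In both models,
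$$\mathbb E\ln S_1=L+d\ln(1-1/k),\qquad\mathbb E\frac{S_2}{S_1}=\frac1{2k}+O(L/k^2),\qquad\mathbb E\frac{S_3}{S_1}=O(k^{-2}).$$
Since $L+\frac d2\ln(1-1/k)=\frac c{2k}+O(L/k^2)$, we obtain
$$\Sigma(d)\le\frac{c-1}{2k}+O(L/k^2).$$
This is negative for $-1\le c\le1-CL/(2k)$ if $C$ is large, and this range contains an integer $d$. Taking the least real $d$ in the range for the binomial graph, and the least integer $d$ for the regular graph, proves part 2. ∎
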